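\documentclass{article}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\title{On a question of Erd\H os about unit circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
A set of $n$ points in the plane can span a quadratic number of lines with three points each. Erd\H os conjectured that this is impossible for unit circles. Subquadratic bounds were known for points on special curves, by methods that go back to Elekes and R\'onyai, but the general bound remained quadratic. We prove the conjecture: only $o(n^2)$ unit circles contain three or more of $n$ given points. Equivalently, $n$ unit circles have $o(n^2)$ triple points. The proof turns a counterexample into a family of almost straight rich curves on a cartesian product, and uses these to move the problem into a finitely generated field. As an application, $n$ points in general position determine a superlinear number of distinct circumradii.
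\end{abstract}

\section{Introduction}

\subsection{Background}
Let $h(n)$ be the largest possible number of unit circles that each contain at least three points of an $n$-point set in $\R^2$. Two points lie on at most two unit circles, so $h(n)\le n(n-1)/3$; see \cite{HM}. Elekes \cite{E84} showed that $h(n)\ge cn^{3/2}$. His points are the sums of two out of $m$ generic unit vectors, and the centres are the sums of three.

For lines the trivial bound has the right order, as a square grid shows. Erd\H os, who raised the problem in 1975 \cite{Er}, expected unit circles to behave differently. See also \cite{BMP} and Problem 104 in \cite{Bl}.

\begin{conjecture}[Erd\H os]\label{conj}
We have $h(n)=o(n^2)$.
\end{conjecture}

He also asked whether $h(n)=O(n^{3/2})$. Drawing a unit circle around each point shows that $h(n)$ is the largest number of triple points of $n$ unit circles. In this form the following special case is known.

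\begin{theorem}[Raz--Sharir--Solymosi \cite{RSS}]\label{thm:RSS}
Fix three distinct points, and take a family of $n$ unit circles through each of them. Then $O(n^{11/6})$ points lie on a circle from each family.
\end{theorem}

The first subquadratic bound here, which confirmed a conjecture of Sz\'ekely, is due to Elekes, Simonovits and Szab\'o \cite{ESS}. They also treated certain other one-parameter families. Solymosi and Zahl \cite{SZ} later lowered the exponent in the underlying real Elekes--Szab\'o theorem to $12/7$.

These results descend from the theorem of Elekes and R\'onyai \cite{ER} on surfaces with many points on a cartesian product. They need each circle to be described by one real parameter. For arbitrary unit circles we know of no earlier bound below quadratic order.

\subsection{Results}
We prove Conjecture~\ref{conj}.

\begin{theorem}\label{thm:main}
For every $\delta>0$ there exists $n_0=n_0(\delta)$ with the following property.\\
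If $n>n_0$ and $P\subset\R^2$ has $n$ points, then fewer than $\delta n^2$ unit circles contain three or more points of $P$.
\end{theorem}

By scaling, the same holds for any fixed radius. This has the following consequence, for which the trivial estimate gives only a linear bound.

\begin{corollary}\label{cor:radii}
For every $M$ there exists $n_0=n_0(M)$ with the following property.\\
If $n>n_0$ points in $\R^2$ have no three on a line and no four on a circle, then the circles through three of them have more than $Mn$ distinct radii.
\end{corollary}

Section~\ref{sec:prelim} collects the tools, including a Line Lemma and a Square Lemma. In Section~\ref{sec:growth} we construct the finitely generated field, and in Section~\ref{sec:proof} we prove Theorem~\ref{thm:main}. Section~\ref{sec:apps} contains the proof of Corollary~\ref{cor:radii} and describes what is left open.

\subsection{Outline of proofs}
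Our outline resembles the scheme of Elekes and R\'onyai, in the form given by Schwartz, Solymosi and de Zeeuw \cite{SSZ}. There one fixes a variable to get curves that are rich on an $n\times n$ cartesian product, reduces these curves to lines, and finishes with an algebraic argument.

Suppose that $\delta n^2$ triples $(p,q,r)$ lie on different unit circles. No cartesian product is given, so we make one. We record each centre by two ranks, which places the triples in $\{0,\dots,n\}^2$. Fixing one of $p,q,r$ gives a rich path in this product. By the ergodic theorem, these paths look like straight lines on all large but bounded scales, and the three paths through a typical triple have different directions.

Take the points involved in a fixed disc of the product, and let $K$ be the field generated by their coordinates. A path that runs just outside the disc is crossed by many paths that enter it. Its point is therefore overdetermined, and should again have coordinates in $K$. Repeating this, we find an infinite dense configuration over the one field $K$.

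Now let $d$ be the squared distance between $p$ and $q$. The centre of the circle is a rational function of $p,q,r$, so
\[
d(4-d)\ \text{is a square in } K.
\]
No distance is popular, so in the limit $d$ is transcendental. We may then view $K$ as a function field, in which a square has only multiple zeros. This forces so many tangencies that the points must lie on a single unit circle, a contradiction.

One difficulty remains. Two points lie on two unit circles, so an overdetermined point may have a twin that satisfies the same equations. We show that twins lead to two more special kinds of configuration, and we rule those out first.

Several ingredients have precedents. Solymosi \cite{So} studied dense arrangements through their local structure. Double covers and Faltings' theorem were applied to rational distance sets by Solymosi and de Zeeuw \cite{SdZ}. Passing from squares to tangencies is familiar from Vojta's work on B\"uchi's problem \cite{Vo}, and bounding common zeros by auxiliary polynomials from that of Corvaja and Zannier \cite{CZ}. In Section~\ref{subsec:seq} we use Bergelson's intersectivity argument \cite{Be}.

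\section{Preliminaries}\label{sec:prelim}

\subsection{Discrete geometry}
We need two known results. The first is due to Spencer, Szemer\'edi and Trotter \cite{SST}.

\begin{theorem}\label{thm:SST}
Among $N$ points in $\R^2$, each nonzero distance occurs $O(N^{4/3})$ times. For $j\ge2$, the number of unit circles containing at least $j$ of the points is $O(N^2/j^3+N/j)$.
\end{theorem}

Given $k$ and $\eps$, call a unit circle \emph{small} if it contains at most $k$ of the points, \emph{large} if it contains more than $\eps N$, and \emph{medium} otherwise. Summing over dyadic values of $j$ gives the following.

\begin{corollary}\label{cor:rich}
For $N$ sufficiently large there are $O(1/\eps)$ large circles, and $O(N^2/k+\eps N^2)$ pairs of points lie on a medium circle.
\end{corollary}

The second result is from Raz, Sharir and de Zeeuw \cite[Section 6]{RSZ}.

\begin{theorem}\label{thm:RSZ}
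Let $C_1,C_2,C_3\subset\C^2$ be irreducible curves of degree at most $e$, not necessarily distinct, and let $S_a\subset C_a$ have size $n$. Then $S_1\times S_2\times S_3$ contains $O_e(n^{11/6})$ collinear triples of distinct points, unless $C_1\cup C_2\cup C_3$ is a line or a cubic curve.
\end{theorem}

Let $\RR$ be the ultrapower of $\R$ along a nonprincipal ultrafilter on $\mathbb N$, and let $\Omega=\RR(i)$, an algebraically closed field. We call the points of $\RR^2$ \emph{real}. A finite configuration described by polynomial equations and inequalities exists in $\RR^2$ if and only if it exists in $\R^2$. We move between the two planes without comment.

On $\Omega^2$ we use the coordinates $z=x+iy$ and $w=x-iy$, and we put
\[
d(p,q)=(z_p-z_q)(w_p-w_q),\qquad \Delta(p,q)=d(p,q)\bigl(4-d(p,q)\bigr).
\]
The unit circle about $c$ is given by $d(c,\cdot)=1$. Two distinct points of $\Omega^2$ lie on at most two unit circles. If distinct real points $q,r$ lie on the unit circle about $c$, then the possible centres are $c$ and $q+r-c$.

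If distinct real points $p,q,r$ lie on the unit circle about $c$, then $c$ is rational in their coordinates. Let $J$ be the rotation by $\pi/2$, and write $c-(p+q)/2=\lambda J(p-q)$. Then $\Delta(p,q)=(2\lambda\, d(p,q))^2$, so
\begin{equation}\label{eq:square}
\Delta(p,q)\ \text{is a square in}\ \Q(p,q,r).
\end{equation}

A \emph{system} consists of three disjoint \emph{classes} of real points, called vertices, and a set of triples $(p,q,r)$ with one vertex from each class. Each triple must lie on a unit circle, whose centre we denote by $c$. Different triples must have different centres and share at most one vertex. A sequence of systems is \emph{dense} if they have at most $n$ vertices and at least $\delta n^2$ triples, where $\delta>0$ is fixed and $n\to\infty$.

\subsection{The Line Lemma}
Write $B_N$ for the disc of radius $N$ about the origin.

\begin{lemma}[Line Lemma]\label{lem:line}
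The ultraproduct of a dense sequence of systems contains a set $E$ of triples that can be identified with a subset of $\Z^2$ containing $0$, so that the following holds. There are constants $C\ge1$ and $0<\theta\le\pi/2$, and for $a=1,2,3$ a bijection $T_a:E\to E$ and a map $v_a:E\to\R^2$, with these properties.
\begin{enumerate}
\item The triples $x$ and $T_ax$ have the same $a$-th vertex, and $T_a$ has no periodic points.
\item We have $v_a(T_ax)=v_a(x)$ and $1/C\le|v_a(x)|\le C$. The lines spanned by $v_1(x),v_2(x),v_3(x)$ make angles of at least $\theta$ with each other.
\item Fix $\eps>0$, and call $x$ \emph{$N$-regular} if
\[
|T_a^kx-x-kv_a(x)|\le\eps\max(|k|,N)\quad\text{for all $a$ and all }k\in\Z.
\]
Each $x\in E$ is $N$-regular for large $N$. For fixed $t$, all but $o(N^2)$ points of $E\cap B_{tN}$ are $N$-regular. For fixed $x$ and $a$, all but $o(N)$ of the points $x,T_ax,\dots,T_a^Nx$ are $N$-regular.
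\item For each $(p,q,r)\in E$, both $d(p,q)$ and $d(-p,q)$ are transcendental over $\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Constructing the product.} Choose axes so that the vertices have distinct abscissae. In each triple, two vertices lie weakly below the centre or two lie weakly above it. After reflecting and passing to dense subsystems, there are two classes $A,B$ whose vertices lie weakly below the centre in every triple.

Sort $A\cup B$ by abscissa and cut it into $M$ nearly equal blocks, for a large constant $M$. Only $O(n^2/M)$ triples have their $A$- and $B$-vertices in the same block. Keeping one pair of blocks, we may assume that all of $A$ lies to the left of all of $B$.

The upper unit semicircle about a point $p$ is the graph of a function $f_p$. For $p\in A$ and $q\in B$, the difference $f_q-f_p$ is strictly increasing where it is defined. For the centre $c$ of a triple, let $\alpha(c)$ and $\beta(c)$ count the semicircles from $A$ and from $B$ that pass strictly above $c$.

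We claim that $(\alpha,\beta)$ is injective. Suppose it takes the same value at two centres $c\ne\tilde c$. They are not on one vertical line, since the lower one would have larger $\alpha$. Say $c$ is on the left. At least $\alpha(c)+1$ semicircles from $A$ pass through or above $\tilde c$, so one of them, $f_p$, does not pass strictly above $c$. Likewise some $f_q$ from $B$ passes through or above $c$, but not strictly above $\tilde c$. As $p$ is to the left of $q$, both functions are defined at both abscissae. Then $f_q-f_p$ is nonnegative at the first and nonpositive at the second, a contradiction.

So we may identify the triples with points of $\{0,\dots,n\}^2$. The triples with a given $a$-th vertex have their centres on the unit circle about that vertex. Let $T_a$ send each of them to the next in cyclic order. A point that travels around this circle enters and leaves the region below any one semicircle $O(1)$ times. Hence
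\begin{equation}\label{eq:var}
\sum_x|T_ax-x|=O(n^2).
\end{equation}

\emph{Constructing the directions.} Regard $\{0,\dots,n\}^2$ as a torus, and take the ultraproduct with its Loeb probability measure $\mu$ \cite{Lo}. The group $\Z^2$ acts on it freely and preserves $\mu$. The triples form a set $F$ of positive measure, and each $T_a$ is a measure-preserving bijection of $F$.

By \eqref{eq:var}, the displacement $T_ax-x$ lies in $\Z^2$ almost everywhere and is integrable. By Birkhoff's theorem, $(T_a^kx-x)/k$ converges almost everywhere to a $T_a$-invariant vector $v_a(x)$ as $k\to\pm\infty$.

Cycles of $T_a$ of length at most $m$ contain at most $mn$ triples, so the periodic points form a null set. By Theorem~\ref{thm:SST}, the triples on which $d(p,q)$ or $d(-p,q)$ takes a given real value form a null set. There are countably many algebraic numbers, so property 4 holds almost everywhere.

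Next we show that $v_a(x)$ and $v_b(x)$ are linearly independent almost everywhere, for $a\ne b$. Suppose they are dependent on a set $G$ of positive measure. By Egorov's theorem we may assume that, uniformly for $y\in G$, we have $|v_b(y)|\le M$ and $T_b^jy=y+jv_b(y)+o(N)$ for $0\le j\le N$. Take a typical $x\in G$, whose $T_a$-orbit visits $G$ with frequency $\tau>0$. For a small $\eta>0$ consider the points
\[
T_b^jT_a^kx,\qquad 0\le k\le N,\quad T_a^kx\in G,\quad 0\le j\le\eta N.
\]
Different $k$ give different $b$-th vertices, so these are $(\tau\eta+o(1))N^2$ distinct lattice points. If $v_a(x)\ne0$, they lie within $o(N)$ of a segment of length $O(N)$. If $v_a(x)=0$, they lie in a disc of radius $M\eta N+o(N)$. For small $\eta$ both are impossible.

\emph{Making the constants uniform.} Choose $F_0\subset F$ of positive measure on which the $|v_a|$ are bounded above and below and the angles are at least some $\theta>0$. Fix $\rho>0$ with $3\rho<\mu(F_0)$. Cycle through $a=1,2,3$ indefinitely. At each step delete the points whose $T_a$-orbit visits the current set with frequency less than $\rho$.

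For fixed $a$, the deletions take place in disjoint $T_a$-invariant sets, and each removes at most a $\rho$-fraction of its invariant set. So the total measure deleted is at most $3\rho$. A set $F_1$ of positive measure remains. The frequencies are conditional expectations, so they converge almost everywhere to those of $F_1$. These are therefore at least $\rho$ almost everywhere on $F_1$.

Replace each $T_a$ by its first return map on $F_1$. This multiplies $v_a$ by an invariant factor between $1$ and $1/\rho$, so properties 1 and 2 hold almost everywhere.

For each rational $\eps>0$, the sets of points that are not $N$-regular decrease to a null set as $N\to\infty$. Apply the pointwise ergodic theorems for $\Z^2$ and for the $T_a$ (see \cite{Kr}) to each of these sets. They show that property 3 holds on $F_1\cap(o+\Z^2)$ for almost every $o\in F_1$. Choose such an $o$ whose $\Z^2$-orbit avoids all the exceptional null sets. Take $E=F_1\cap(o+\Z^2)$, with $o$ as the origin.
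\end{proof}

\subsection{Algebra}
For a meromorphic function $f$ on a compact Riemann surface, let $\bar n(f)$ be the number of its distinct zeros. The first theorem below is a special case of the algebraic form of Yamanoi's second main theorem \cite{Ya}. The second is due to Faltings \cite{Fa}.

\begin{theorem}\label{thm:Ya}
Let $g_1,\dots,g_s$, with $s\ge3$, be distinct meromorphic functions on a compact Riemann surface $X$. There is a constant $M$ such that every meromorphic $f\notin\{g_1,\dots,g_s\}$ on $X$ satisfies
\[
(s-3)\deg f\le\sum_{a=1}^s\bar n(f-g_a)+M.
\]
\end{theorem}

\begin{theorem}\label{thm:Fa}
A curve of genus at least two over a finitely generated field of characteristic zero has finitely many rational points.
\end{theorem}

In the next lemma $G$ is one of the groups $\{1\}$ and $\{1,-1\}$, acting on the plane by multiplication. A finite subset of $\Omega^2$ is \emph{defined over} $K$ if it is invariant under $\mathrm{Aut}(\Omega/K)$.

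\begin{lemma}[Square Lemma]\label{lem:square}
Let $K\subset\Omega$ be a finitely generated field containing $i$. Let $p_1,p_2,\dots$ and $q_1,q_2,\dots$ be two sequences of distinct real points. Assume that each $p_a$ is algebraic over $K$ and each orbit $Gq_j$ is defined over $K$. Put
\[
\Delta_a(q)=\prod_{g\in G}\Delta(gp_a,q).
\]
Suppose that for each $a$ and all sufficiently large $j$, the numbers $d(gp_a,q_j)$, $g\in G$, are transcendental over $\Q$, and $\Delta_a(q_j)$ is a square in $K(p_a)$.

Then some algebraic curve contains infinitely many $q_j$. If $G=\{1\}$, then some unit circle contains infinitely many $q_j$ and infinitely many $p_a$.
\end{lemma}

\begin{proof}
Write $Z=z^{|G|}$, $W=w^{|G|}$ and $V=zw$. At each $q_j$ these take values in $K$. A subscript $a$ denotes the value at $p_a$. A real point is determined by $z$, and also by $w$. So after passing to a subsequence, the $Z_a$ are distinct and nonzero, and so are the $W_a$. Expanding gives
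\begin{equation}\label{eq:factor}
\Delta_a=(Z-Z_a)(W-W_a)F_a,
\end{equation}
where
\[
F_a=\begin{cases}4-(Z-Z_a)(W-W_a)&\text{if }|G|=1,\\
16-8(V+V_a)+(Z-Z_a)(W-W_a)&\text{if }|G|=2.\end{cases}
\]
In Steps 1--3 we assume that every curve contains only finitely many $q_j$, and derive a contradiction.

\medskip\noindent\emph{Step 1: passing to functions.}
Let $x_1,\dots,x_e$ be a transcendence basis of $K$; here $e\ge1$ by hypothesis. Let $u_2,\dots,u_e$ be new indeterminates. The derivation
\[
D=\partial_{x_1}+\sum_{k\ge2}u_k\partial_{x_k}
\]
vanishes on the field $k_0$ generated by the $u_k$ and the $x_k-u_kx_1$. It does not vanish on any transcendental element of $\overline K$.

Embed $k_0$ in $\C$. Then the elements of $\overline K$ become algebraic functions of $x=x_1$, and $D$ becomes $d/dx$, which we denote by a dot. In particular $K\subset\C(X)$ for a compact Riemann surface $X$. Curves over $\C(X)$ also contain only finitely many $q_j$. Indeed, the equations of bounded degree that vanish at given $\overline K$-points form a linear space defined over $\overline K$.

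\medskip\noindent\emph{Step 2: the degrees are bounded.}
Work on a cover of $X$ on which $p_1,\dots,p_{100}$ are defined. Evaluate $Z,V,W$ at $q_j$ for a large $j$, and put $m=\deg Z+\deg W$. We ignore a fixed finite set of points of the cover, which contributes $O(1)$ to each count. Outside it, the $Z_a$ and $W_a$ with $a\le100$ are finite and nonzero, and the $Z_a$ take distinct values.

Consider a zero of $Z-Z_a$ of odd order. Since \eqref{eq:factor} is a square, either $W$ has a pole there or one of the other two factors vanishes. If $F_a$ vanishes, then $|G|=2$ and $V=2-V_a$ at this point. So if $W$ has no pole there, $(Z,W)$ agrees with $(Z_a,W_a)$ or with $(Z_a,(2-V_a)^2/Z_a)$.

There are at most $200<15^2$ such pairs. Hence some nonzero polynomial $H$ over $\overline K$, of degree at most $14$ in each variable, vanishes at all of them. We can take its coefficients to be defined on our cover. For large $j$ the function $H(Z,W)$ is nonzero, and its degree is at most $14m+O(1)$. So the functions $Z-Z_a$ together have at most $\deg W+14m+O(1)$ zeros of odd order. All their other zeros are multiple, and Theorem~\ref{thm:Ya} gives
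\[
97\deg Z\le50\deg Z+\deg W+14m+O(1).
\]
Adding the same inequality with $Z$ and $W$ exchanged gives $47m\le29m+O(1)$. Thus $Z$, $W$ and $V$ have bounded degree as $j$ varies.

\medskip\noindent\emph{Step 3: the motion is rigid.}
Functions of bounded degree on $X$ form finitely many algebraic families. After passing to a subsequence, the triples $(Z,V,W)$ of the $q_j$ correspond to points $y_j$ of one irreducible parameter variety $Y$. Taking $Y$ of least dimension, we may assume that each proper subvariety contains finitely many $y_j$.

Now $Z,V,W$ are rational functions on $X\times Y$. The map $X\times Y\to X\times\C^2$ given by $(Z,W)$ is dominant, since the $q_j$ do not lie on a curve.

Choose a very general point $x_0\in X$, and realize the countable field $\overline K$ by holomorphic germs at $x_0$. We may assume that no nonzero element vanishes at $x_0$, and that no transcendental element has zero derivative there. Let $Y_0\subset Y$ be a smooth dense open set on which $Z,V,W$ are regular at $x_0$, $ZW\ne0$, and $(Z,W)$ is a submersion to $\C^2$. From now on all values are taken at $x_0$.

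At no point of $Y_0$ can we have $\Delta_a=0$ and $\dot\Delta_a\ne0$. Such a simple zero would persist for all nearby parameters. Having a simple zero is a constructible condition, so it would hold on a dense Zariski open subset of $Y$. It would then hold at $y_j$ for large $j$, whereas $\Delta_a(q_j)$ is a square.

Let $\tilde Y$ be a component of the unramified cover of $Y_0$, of degree $|G|$, on which $z$ and $w$ are defined. Then $z,w,\dot z,\dot w$ are regular functions on $\tilde Y$, and $(z,w)$ is a submersion onto a Zariski open subset of $\C^2$. For all but finitely many $a$, this open set meets each of the curves
\[
z=z_a,\qquad w=w_a,\qquad (z-z_a)(w-w_a)=4.
\]
Each of these is a simple component of $\Delta_a=0$. So the derivative of its equation vanishes on its preimage in $\tilde Y$.

For the first curve this says that $z=z_a$ implies $\dot z=\dot z_a$. The image of $(z,\dot z)$ is irreducible and constructible, and it has one-point fibres over infinitely many values of $z$. Hence $\dot z=\varphi(z)$ for a rational function $\varphi$. Similarly $\dot w=\psi(w)$. For all but finitely many $a$ we have $\dot z_a=\varphi(z_a)$ and $\dot w_a=\psi(w_a)$, and the third curve gives
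\[
\frac{\varphi(z)-\varphi(z_a)}{z-z_a}=-\frac{\psi(w)-\psi(w_a)}{w-w_a}
\qquad\text{for }w=w_a+\frac4{z-z_a}.
\]
Letting $z\to\infty$ shows that $\psi'(w_a)$ does not depend on $a$. So $\psi(w)=-\alpha w+\beta'$, and then $\varphi(z)=\alpha z+\beta$, for some constants $\alpha,\beta,\beta'$.

It follows that $(z-z_a)(w-w_a)$ has zero derivative on all of $\tilde Y$. For large $j$, one of the points of $Gq_j$ is represented in $\tilde Y$. So some $d(gp_a,q_j)$ has zero derivative at $x_0$, although it is transcendental. This contradiction proves the first assertion.

\medskip\noindent\emph{Step 4: the curve.}
Let $G=\{1\}$. We may assume that all the $q_j$ lie on an irreducible curve $\Gamma$. It is defined over $K$ and is real, so $z$ and $w$ are nonconstant functions of equal degree on it. No $\Delta_a$ vanishes identically on $\Gamma$.

We claim that one finite subset $\Sigma$ of the normalization of $\Gamma$ contains all the odd-order zeros of all the $\Delta_a$. Otherwise we can choose five of these functions in turn, each with an odd-order zero that is neither a zero nor a pole of the previous ones. Adjoining their square roots gives a geometrically irreducible $(\Z/2)^5$-cover with at least five branch points. Its genus is at least two by the Riemann--Hurwitz formula. It has infinitely many points over a finite extension of $K$, contrary to Theorem~\ref{thm:Fa}.

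For all but finitely many $a$, the zeros of $z-z_a$ on $\Gamma$ are simple, affine, smooth and outside $\Sigma$. By \eqref{eq:factor}, $w-w_a$ must vanish at each of them, so the only one is $p_a$. Thus $z$ and $w$ have degree one, and $\Gamma$ is a line or a circle containing almost all the $p_a$.

Unless $\Gamma$ is a unit circle, $4-d(p_a,\cdot)$ has two simple affine zeros on $\Gamma$. A given point of $\Gamma$ is such a zero for at most two of the $p_a\in\Gamma$. This contradicts the finiteness of $\Sigma$, so $\Gamma$ is a unit circle.
\end{proof}

\section{Constructing the field}\label{sec:growth}

\subsection{Three kinds of system}
For a triple $(p,q,r)$ with centre $c$, call $c'=q+r-c$ its \emph{second centre}. We consider three kinds of system. In each kind, every vertex has a \emph{label}, which is a finite set of points.

\begin{itemize}
\item A \emph{plain} system is any system. The label of $v$ is $\{v\}$.
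\item In a \emph{doubled} system, each vertex $p$ of the first class has a real twin $p'\ne p$. Every triple satisfies $d(p',c')=1$ and $p'\notin\{q,r\}$, and different triples have different second centres. The label of $p$ is $\{p,p'\}$, and any other vertex $v$ has label $\{v\}$.
\item In a \emph{symmetric} system, every triple satisfies $d(p+q+r,c)=1$, and no two of its vertices sum to zero. The label of $v$ is $\{v,-v\}$.
\end{itemize}

Each kind is closed under taking subsystems and exchanging the last two classes. For plain and symmetric systems we may permute all three classes.

Call a vertex $v$ \emph{$m$-ambiguous} if some automorphism of $\Omega$ moves the label of $v$, but fixes the labels of both other vertices in at least $m$ triples containing $v$. Call a kind \emph{determined} if, for every $\gamma>0$, the systems of that kind with at most $N$ vertices have $o(N)$ vertices that are $\gamma N$-ambiguous.

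Given a field $K\subset\Omega$, call a vertex \emph{known} if its label is defined over $K$. A known vertex is algebraic over $K$.

\begin{proposition}\label{prop:growth}
Consider a dense sequence of systems of a determined kind, and let $E$ be as in the Line Lemma. There are a finitely generated field $K\ni i$ and sequences of distinct known vertices $p_1,p_2,\dots$ and $q_1,q_2,\dots$, from the first and second class, with the following property.\\
Whenever $j\ge a$, there is a triple $(p_a,q_j,r)\in E$ with $r$ known.

Moreover, either every curve contains only finitely many $q_j$, or there is a dense sequence of finite subsystems of $E$ whose second classes lie on one irreducible curve.
\end{proposition}

The rest of this section is the proof.

\subsection{Following a line}
Choose $\eta>0$ with $\cos\theta+3\eta\le1$. Put $\gamma=\eta/(2C)$, and use $\eps=\eta/(6C)$ in the definition of regularity. Throughout, $N$ is large and ``regular'' means $N$-regular.

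Let $E_N$ be the system formed by the regular triples in $B_{2N}$. If $x$ is regular, then the triples $T_a^kx$ with $0\le k\le N/C$ lie within $2N$ of $x$. Therefore
\begin{equation}\label{eq:many}
\text{each vertex of $E_N$ lies in at least $N/C$ triples in $B_{4N}$.}
\end{equation}
So $E_N$ has $O(N)$ vertices, and each lies in $O(N)$ triples of $E_N$. In the same way, the regular triples in $B_{4N}$ have $O(N)$ vertices.

\begin{lemma}\label{lem:follow}
Let $x\in E_N$, and let $\xi$ be the point nearest to the origin on the line $x+\R v_a(x)$. Then at least $\gamma N$ triples within distance $\eta N$ of $\xi$ have the same $a$-th vertex as $x$, and the same value of $v_a$.
\end{lemma}
\begin{proof}
Write $\xi=x+tv_a(x)$, so that $|t|\le2CN$. For each integer $k$ with $|k-t|\le\gamma N$, regularity gives
\[
|T_a^kx-\xi|\le C\gamma N+3C\eps N=\eta N.\qedhere
\]
\end{proof}

\subsection{Growing the disc}
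For a field $K$, let $m(N)$ be the number of triples in $E\cap B_N$ that have an unknown vertex.

\begin{lemma}\label{lem:grow}
There is a finitely generated field $K\ni i$ for which $m(N)=o(N^2)$.
\end{lemma}
\begin{proof}
We show that, with an error term independent of $K$,
\begin{equation}\label{eq:step}
m(N)\le\gamma^2N^2/12\quad\Longrightarrow\quad m((1+\eta)N)=o(N^2).
\end{equation}
Call a vertex \emph{heavy} if it lies in at least $\gamma N$ triples in $B_N$. Under the hypothesis of \eqref{eq:step}, at most $\gamma N/4$ heavy vertices are unknown.

Let $x\in B_{(1+\eta)N}$ be regular, and suppose that its $a$-th vertex $v$ is unknown. Lemma~\ref{lem:follow} gives $\gamma N$ triples $y$ that contain $v$ and lie within $\eta N$ of $\xi$. They all lie in $B_{2N}$.

Suppose that such a $y$ is regular, and let $b\ne a$. The vector $\xi$ is orthogonal to $v_a(y)$, and the line $y+\R v_b(y)$ makes an angle of at least $\theta$ with $v_a(y)$. So this line passes within
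\[
|\xi|\cos\theta+\eta N\le(1-\eta)N
\]
of the origin. By Lemma~\ref{lem:follow} again, the $b$-th vertex of $y$ is heavy.

Each unknown heavy vertex other than $v$ shares at most one triple with $v$. This leaves two possibilities. Either $v$ lies in at least $\gamma N/2$ irregular triples in $B_{2N}$, or it lies in at least $\gamma N/4$ triples of $E_N$ whose other vertices are known.

The first holds for $o(N)$ vertices, by property 3 of the Line Lemma. In the second case, some automorphism over $K$ moves the label of $v$, so $v$ is $\gamma N/4$-ambiguous in $E_N$. This also holds for only $o(N)$ vertices, because the kind is determined. These vertices lie in $o(N^2)$ triples of $E_N$, and only $o(N^2)$ triples in $B_{2N}$ are irregular. This proves \eqref{eq:step}.

Choose $N_0$ so that the error term in \eqref{eq:step} is below $\gamma^2N^2/12$ for all $N\ge N_0$. Let $K$ be generated by $i$ and the coordinates of the vertices of the finitely many triples in $B_{N_0}$, together with those of their twins. Then $m(N_0)=0$. By induction, \eqref{eq:step} applies to every $N=(1+\eta)^kN_0$. Since $m$ is monotone, the lemma follows.
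\end{proof}

\subsection{Choosing the sequences}\label{subsec:seq}
Fix this $K$. By \eqref{eq:many} and Lemma~\ref{lem:grow}, only $o(N)$ vertices of $E_N$ are unknown.

Fix $x\in E$ and $a$. All but $o(N)$ of the triples $T_a^kx$ with $0\le k\le N/C$ lie in $E_N$. Apart from the $a$-th vertex, their vertices are distinct. So in all but $o(N)$ of them, both of the other vertices are known.

Taking $a=2$, we find infinitely many known vertices $p$ of the first class. For each of these, let $Q(p)$ be the set of known $q$ such that $(p,q,r)\in E$ for a known $r$. Let $Q_N$ be the second class of $E_N$. Taking $a=1$, we see that $|Q(p)\cap Q_N|\ge N/(2C)$ for all large $N$.

Let $Q$ be the second class of $E$. For $S\subset Q$, let $\nu(S)$ be the limit of $|S\cap Q_N|/|Q_N|$ along a nonprincipal ultrafilter. This is a finitely additive probability measure that vanishes on finite sets. Since $|Q_N|=O(N)$, the numbers $\nu(Q(p))$ have a common positive lower bound.

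The measure $\nu$ defines a Borel probability measure on the space of ultrafilters on $Q$. By Fatou's lemma, the ultrafilters that contain infinitely many of the sets $Q(p)$ form a set of positive measure. Choose one that contains no finite set, and that contains no set $Q\cap\Gamma$ of measure zero with $\Gamma$ an irreducible curve over $\overline K$. This excludes only countably many null sets.

Let $Q(p_1),Q(p_2),\dots$ belong to this ultrafilter, with the $p_a$ distinct. Choose distinct $q_j\in Q(p_1)\cap\dots\cap Q(p_j)$, with $q_j$ outside the first $j$ curves of measure zero in some enumeration. This gives the first assertion of Proposition~\ref{prop:growth}.

Suppose that an irreducible curve $\Gamma$ contains infinitely many $q_j$. Then it is defined over $\overline K$, and $\nu(Q\cap\Gamma)>0$. So for infinitely many $N$ it contains at least a constant times $N$ vertices of $Q_N$. By \eqref{eq:many}, the regular triples in $B_{4N}$ with second vertex on $\Gamma$ form a dense sequence of systems. This completes the proof of Proposition~\ref{prop:growth}.

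\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We rule out the three kinds in turn. Each case is used to show that the next kind is determined.

\subsection{The symmetric case}
Identify real points with complex numbers, and define
\[
\Phi(p)=\bigl(p^2,\ |p|^4-2|p|^2\bigr).
\]
This is a polynomial map from the plane to three-space, and it identifies a real point $p$ only with $-p$. Its image lies on the quartic surface
\[
S:\qquad(X_1^2+X_2^2-X_3)^2=4(X_1^2+X_2^2).
\]
This surface contains no real line. Indeed, along an affine line on which $(X_1,X_2)$ varies, the two sides have different degrees. For fixed $(X_1,X_2)$ there are at most two values of $X_3$. Finally, $S$ has only one real point at infinity.

\begin{lemma}\label{lem:lift}
Let $(p,q,r)$ be a triple of a symmetric system. Then $\Phi(p),\Phi(q),\Phi(r)$ are distinct and collinear. If the three labels are defined over a field $K\ni i$, then $\Delta(p,q)\Delta(-p,q)$ is a square in $K$.
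\end{lemma}
\begin{proof}
It suffices to verify the identities over $\R$. Write the unit vectors $p-c$, $q-c$, $r-c$, $p+q+r-c$ as $u_k=e^{2i\theta_k}$, for $k=1,\dots,4$. Then $p-q=u_1-u_2$ and $p+q=u_4-u_3$. Put
\begin{gather*}
\kappa_p=\cos(\theta_2+\theta_3-\theta_1-\theta_4),\qquad
\kappa_q=\cos(\theta_1+\theta_3-\theta_2-\theta_4),\\
\kappa_r=\cos(\theta_1+\theta_2-\theta_3-\theta_4),\qquad
\omega=e^{i(\theta_1+\theta_2+\theta_3+\theta_4)}.
\end{gather*}
With $s=4\sin(\theta_1-\theta_2)\sin(\theta_4-\theta_3)=2(\kappa_q-\kappa_p)$, we get
\[
p^2-q^2=-s\omega,\qquad|p|^2-|q|^2=s\kappa_r,\qquad|p|^2+|q|^2-2=-2\kappa_p\kappa_q.
\]
Hence $\Phi(p)-\Phi(q)=-s\,(\omega,\,2\kappa_p\kappa_q\kappa_r)$. The last vector is symmetric in $p,q,r$, so the three images are collinear. They are distinct because no two vertices are equal or opposite.

The same formulas show that $\kappa_r^2=(|p|^2-|q|^2)^2/|p^2-q^2|^2$ lies in $K$, and by symmetry so do $\kappa_p^2$ and $\kappa_q^2$. Finally,
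\[
\Delta(p,q)\Delta(-p,q)=s^2\bigl(4\cos(\theta_1-\theta_2)\cos(\theta_4-\theta_3)\bigr)^2=16(\kappa_q^2-\kappa_p^2)^2.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:sym}
There is no dense sequence of symmetric systems.
\end{proposition}
\begin{proof}
Suppose that an automorphism $\sigma$ moves the label of $r$, so that $\sigma\Phi(r)\ne\Phi(r)$. If it fixes the labels of $p$ and $q$ in a triple $(p,q,r)$, then $\Phi(p)$ and $\Phi(q)$ lie on the line through $\Phi(r)$ and $\sigma\Phi(r)$. This line is then real, so it meets $S$ in at most four points. Hence there are only $O(1)$ such triples. The same holds in the other classes, so the symmetric kind is determined.

Suppose there is a dense sequence, and apply Proposition~\ref{prop:growth}. By Lemma~\ref{lem:lift}, the Square Lemma applies with $G=\{1,-1\}$, so some curve contains infinitely many $q_j$. We therefore get a new dense sequence whose second classes lie on irreducible curves of bounded degree. Permute the classes and repeat this twice. Now each of the three classes lies on an irreducible curve of bounded degree.

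The images under $\Phi$ lie on three irreducible curves of bounded degree in $S$, and they form quadratically many collinear triples. These curves are real, since they contain many real points, so none is a line. Apply Theorem~\ref{thm:RSZ} to a generic projection. It shows that the three curves coincide in one irreducible cubic.

This cubic contains three collinear points, so it lies in a plane, which is real. The plane meets the quartic $S$ in the cubic and a residual real line. But $S$ contains no real line.
\end{proof}

\subsection{Applying the Square Lemma}
The other two kinds share their last step.

\begin{lemma}\label{lem:finish}
If the plain kind or the doubled kind is determined, then there is no dense sequence of that kind.
\end{lemma}
\begin{proof}
Suppose there is one. Use Corollary~\ref{cor:rich} with $k$ large and $\eps$ small, and delete the triples in which $p,q$ or $p,r$ lie on a medium circle. There are $O(1)$ large circles, and $O(1)$ vertices lie on two of them. Delete the triples containing such a vertex, and those whose own circle is large. The sequence is still dense.

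In each remaining triple, at least one of the pairs $p,q$ and $p,r$ lies on no large circle. Exchange the last two classes if necessary and keep half of the triples. Then every unit circle through the first two vertices of a triple is small. This property passes to $E$.

Now apply Proposition~\ref{prop:growth}. The known vertices of the last two classes have coordinates in $K$. By \eqref{eq:square}, $\Delta(p_a,q_j)$ is a square in $K(p_a)$ for $j\ge a$. So the Square Lemma applies with $G=\{1\}$. It gives a unit circle through some $p_a$ and infinitely many $q_j$, and this circle is not small.
\end{proof}

\subsection{The doubled case}

\begin{proposition}\label{prop:dbl}
There is no dense sequence of doubled systems.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:finish}, it suffices to show that this kind is determined.

First suppose that $\sigma$ fixes $q$ and $r$ in five triples containing $p$. In each triple it fixes or exchanges $c$ and $c'$, and it does the same thing in at least three. Three distinct unit circles have at most one common point. So $\sigma$ either fixes $p$ and $p'$ or exchanges them. Thus no vertex of the first class is $5$-ambiguous.

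Next suppose that $\sigma q\ne q$, and that $\sigma$ fixes $r$ and $\{p,p'\}$ in a triple $(p,q,r)$. The unit circles through $p,r$ have centres $c$ and $p+r-c$. Those through $p',r$ have centres $c'$ and $p'+r-c'$. One of $\sigma c,\sigma c'$ belongs to the first pair and the other to the second. Since $q=c+c'-r$, there are three possibilities:
\[
\sigma q-q=(p-c)+(r-c),\qquad\sigma q-q=(p'-c')+(r-c'),\qquad\sigma q+q=p+p'.
\]
A nonzero real vector is an ordered sum of two real unit vectors in at most two ways. So in the first case $c'=q+(r-c)$ has at most two possible values, and in the second case $c=q+(r-c')$ does. For given $q$ and $\sigma$, these cases account for at most four triples.

Hence a $\gamma N$-ambiguous vertex $q$ lies in at least $\gamma N-4$ triples on which $p+p'$ has a constant value $s(q)$. These triples have distinct first vertices, so $s(q)$ takes $O(1/\gamma)$ values as $q$ varies.

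If a positive fraction of $N$ vertices $q$ were $\gamma N$-ambiguous, for arbitrarily large $N$, then quadratically many triples would have $p+p'=s$ for one $s$. Move the origin to $s/2$. Then $p'=-p$, and the condition $d(p',c')=1$ becomes $d(p+q+r,c)=1$. After deleting the $O(N)$ triples with two opposite vertices, we have a dense sequence of symmetric systems. This contradicts Proposition~\ref{prop:sym}. The third class is treated in the same way.
\end{proof}

\subsection{The general case}

\begin{lemma}\label{lem:plain}
The plain kind is determined.
\end{lemma}
\begin{proof}
Otherwise, for arbitrarily large $N$, a positive fraction of $N$ vertices are $\gamma N$-ambiguous. We may assume that they are in the first class. For each such $p$, choose a witnessing automorphism $\sigma$, keep only the witnessing triples, and put $p'=\sigma p\ne p$.

In each of these triples, $\sigma c$ is $c$ or $c'$. It equals $c$ at most twice, since then both $p$ and $p'$ lie on the unit circle about $c$. Delete those triples. In the others $c'=\sigma c$. So $d(p',c')=1$, and the triples containing $p$ have distinct second centres. The point $p'$ is real, because it lies on three distinct real unit circles and so does its complex conjugate. Delete the $O(N)$ triples with $p'\in\{q,r\}$.

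It remains to make all the second centres distinct. Apply Corollary~\ref{cor:rich} with $k$ large and $\eps$ small to the unit circles about them. A large circle occurs at most once for each $p$, so large circles account for $O(N/\eps)$ triples. Medium circles account for $O(N^2/k+\eps N^2)$ triples. A small circle occurs at most $k^2$ times.

Keeping one triple for each small circle gives a dense sequence of doubled systems. This contradicts Proposition~\ref{prop:dbl}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that for arbitrarily large $n$, there are $n$ points with $\delta n^2$ unit circles containing three of them. Choose one triple on each circle. Each triple shares a pair with at most three others, so we can keep a quarter of the triples with no pair repeated. Split the points at random into three classes. On average $2/9$ of the remaining triples have one point in each class. This gives a dense sequence of plain systems, which is impossible by Lemmas~\ref{lem:plain} and~\ref{lem:finish}.
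\end{proof}

\section{Applications and Limitations}\label{sec:apps}

\subsection{Distinct radii}
\begin{proof}[Proof of Corollary~\ref{cor:radii}]
The points determine $\binom n3$ different circles. By Theorem~\ref{thm:main} and scaling, for large $n$ each radius occurs fewer than $n^2/(12M)$ times. So there are more than $Mn$ radii.
\end{proof}

\subsection{Limits of the method}
The proof uses ultraproducts and pointwise ergodic theorems, and it gives no explicit rate at which $h(n)/n^2$ tends to zero. In particular, we do not obtain a bound $O(n^{2-c})$, as in Theorem~\ref{thm:RSS}. Erd\H os's stronger question, whether $h(n)=O(n^{3/2})$, remains open.

The order of the real numbers is used to build the cartesian product in the Line Lemma, so the proof does not cover complex unit circles. The distinction between circles and lines comes from \eqref{eq:square}. The line through two points is defined without a square root, so the Square Lemma has no counterpart for lines, where quadratically many triples do occur.

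\end{document}
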